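\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Nb}{\mathbb N}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Pb}{\mathbb P}
\newcommand{\mM}{\mathcal M}
\newcommand{\mH}{\mathcal H}
\newcommand{\mO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\supp}{supp}
\newenvironment{pf}{\par\noindent{\bf Proof.}}{\hfill$\Box$\par\medskip}

\begin{document}

\title{A Tsen--Lang Theorem in Banach Algebraic Geometry}
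\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local-global principle for homogeneous equations over Banach algebras, valid in every dimension and over Archimedean and non-Archimedean fields alike. We deduce a theorem of Tsen--Lang type for the function fields of analytic geometry. Over an algebraically closed base field of characteristic zero, every system of forms in sufficiently many variables has a non-trivial zero in the field of meromorphic functions of an affinoid space, of a Stein compact set, or of a formal or analytic germ. The number of variables needed depends only on the dimension and on the number and degrees of the forms. In particular, $\Cb((z_1,\dots,z_n))$ has finite $u$-invariant and satisfies a period-index bound for every $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our starting point is the work of Bambozzi, Ben-Bassat and Kremnizer \cite{BaBe, BBK}, where affinoid and Stein spaces over any valued field are treated as affine schemes, and their coverings are characterized by a descent property for modules. That theory is linear. Here we ask whether \emph{non-linear} equations over analytic algebras can also be solved by descent, and whether they behave as they do over finitely generated algebras. The basic test is the theorem of Tsen and Lang \cite{Lang}: over the function field of an $n$-dimensional variety over an algebraically closed field, a form of degree $d$ in more than $d^n$ variables has a non-trivial zero. Its proof counts coefficients of polynomials, and this count is not available for power series in several variables.

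We prove two main theorems. Theorem \ref{thm:local_global} is a local-global principle. It says that a sum of forms in separate variables has a regular zero over a Banach algebra, or over a projective scheme over it, as soon as each summand has one at every point of the Berkovich spectrum. The number of summands needed depends only on the degree and on the dimension.

Theorem \ref{thm:main} is its application to function fields. Write $u_d(L)$ for the largest number of variables of a diagonal form of degree $d$ without non-trivial zeros over a field $L$, so that $u_2$ is the $u$-invariant. Let $R$ be an integral domain which is strictly $k$-affinoid, or dagger affinoid over $k=\Cb$, or complete Noetherian local with residue field $k$. Let $L$ be a finitely generated extension of $\Frac R$, let $n=\dim R+\trdeg(L/\Frac R)$, and let $d$ be invertible in $k$. We show that
\[ u_d(L)<(4d)^{2n(n+1)}(u+1), \]
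where $u$ is any bound for $u_d$ on the \emph{algebraic} function fields over $k$ of transcendence degree at most $n$. If $k$ is algebraically closed one can take $u=d^n$. A theorem of Brauer then gives zeros of arbitrary systems of forms, and we also obtain bounds for the symbol length and the index of Brauer classes. These consequences are collected in Corollary \ref{cor:summary}.

The main difficulty is that local solutions cannot be made to agree on overlaps, and that the number of open sets involved is not bounded. Instead of gluing the local solutions, we multiply them by sections which peak on the corresponding open sets, and add them. Solutions living on disjoint sets can share the same variables, because their cross terms are negligible. The result is an approximate zero, which Newton's method corrects.

Section \ref{sec:2} introduces the spaces and the notion of dimension that we use. Section \ref{sec:3} contains the technical results on coverings and norms. The local-global principle is proved in Section \ref{sec:4}. In Section \ref{sec:5} it is applied twice, first to the formal neighborhood of the divisor where a diagonal form degenerates, and then to the whole space. Section \ref{sec:6} says what remains open.

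Earlier results on these fields give sharp bounds in small dimension. Patching gives local-global principles and $u$-invariants for \emph{curves} over complete fields, by Harbater, Hartmann and Krashen \cite{HHK} and, on Berkovich curves, by Mehmeti \cite{Meh}. These are the closest precedents of Theorem \ref{thm:local_global}. Two-dimensional local rings are treated in \cite{CTOP}, and the $u$-invariant of $\Cb((z_1,z_2,z_3))$ in \cite{Hu}. Benoist determined the cohomological dimension of the field of meromorphic functions on a Stein compact set \cite{Ben1}, and solved the period-index problem on Stein surfaces \cite{Ben2}. Finite cohomological dimension, however, does not bound the $u$-invariant. In arbitrary dimension, Leep \cite{Leep} computed the $u$-invariant of $p$-adic function fields, by a method specific to quadratic forms. To our knowledge, the finiteness of the $u$-invariant was open for $\Cb((z_1,\dots,z_n))$ with $n\ge4$, and for affinoids and Stein compact sets of general dimension.

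Several ideas are borrowed. Adding peak sections sorted into boundedly many colors imitates Donaldson \cite{Don}. The count of exponents in the proof of Theorem \ref{thm:local_global} is an elementary relative of Skoda's division theorem \cite{Sko}. The rescaling in Lemma \ref{lem:divisor} is the one used in Tougeron's implicit function theorem \cite{Tou}, and Lemma \ref{lem:symbols} adapts an argument of Matzri \cite{Matz}.

\subsection{Notation}

\begin{itemize}
\item Rings are commutative and unital, and $\kappa(\fp)$ is the residue field of a point $\fp$ of a scheme.
\item An integer $d\ge2$ is fixed. A \emph{form} is a homogeneous polynomial, of degree $d$ unless otherwise stated. Its differential at $z$ is $dF_z$.
\item $F\perp F'$ is the sum of two forms in disjoint sets of variables.
\item $u_d(L)$ is the supremum of the $N$ for which some form $a_1X_1^d+\dots+a_NX_N^d$ over the field $L$ has only the trivial zero.
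\item We put $b(n)=\binom{d(n+1)-1}{n}$. Then $b(n)\le(d-1)^n\binom{2n+1}{n}\le(4d)^n$.
\item A \emph{valued base field} is $\Cb$ or a complete non-trivially valued non-Archimedean field. Dagger affinoid algebras are as in \cite{BaBe}. Over $\Cb$, they are the quotients of the rings of germs of holomorphic functions on closed polydiscs.
\end{itemize}

\section{Projective Banach algebraic geometry}\label{sec:2}

\subsection{Spectra}

Norms on Banach rings are submultiplicative but not necessarily ultrametric. The spectrum $\mM(A)$ of a Banach ring is its compact space of bounded multiplicative seminorms. We use three facts from \cite[1.2.1, 1.2.4, 1.3.1]{Ber}. The spectrum is non-empty if $A\ne0$. An element is invertible if it vanishes nowhere on $\mM(A)$. The spectral radius $\lim\|a^m\|^{1/m}$ is the maximum of $|a|$ on $\mM(A)$. Since maximal ideals are closed, each of them is the kernel of a point of $\mM(A)$.

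We call $A$ a \emph{Tate} Banach ring if it has a unit $\varpi$ with $\|\varpi\|<1$ and $\|\varpi^{-1}\|=\|\varpi\|^{-1}$. Then $|\varpi|=\|\varpi\|$ on $\mM(A)$. Non-zero Banach algebras over a valued base field are Tate. For another example, let $C$ be a Noetherian domain, $\delta\ne0$ a non-unit, and $\widehat C$ the $\delta$-adic completion. Then $\widehat C[1/\delta]$ is Tate, with $\varpi=\delta$, for the norm $\|a\|=\inf\{2^{-m}: a\in\delta^m\widehat C\}$.

\begin{defn}
A \emph{projective algebra} over a Tate Banach ring $A$ is a graded ring $G=A[T_0,\dots,T_s]/I$, where each homogeneous component $I_m$ is closed in the finite free module $A[T]_m$. Its \emph{spectrum} $Y=Y(G)$ is the set of pairs $x$ formed by a point $\fp\in\Proj G$ and an absolute value on $\kappa(\fp)$ which is bounded on $A$ by the norm. The completion of $\kappa(\fp)$ is denoted by $\mH(x)$.
\end{defn}

We give $Y$ the weakest topology such that, for $h,h'\in G_m$, the set $\{h\neq0\}$ is open and $|h'/h|$ is continuous on it. The subset where $|T_j/T_i|\le1$ for all $j$ is closed in the spectrum of the ring of absolutely summable series in the $T_j/T_i$. Hence $Y$ is compact. On that subset we put $|h(x)|=|h/T_i^m|(x)$ for $h\in G_m$. This defines a continuous function on $Y$, multiplicative in $h$. For $G=A[T_0]$ we have $Y=\mM(A)$.

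\subsection{Tropical dimension}

\begin{defn}
We say that $G$ has \emph{tropical dimension at most $n$} if there is a graded subring $G'\subset G$, dense in each degree, such that for all $f_0,\dots,f_{n+1}\in G'$ homogeneous of the same degree the image of
\[ \{f_0\cdots f_{n+1}\ne0\}\longrightarrow\Rb^{n+1},\qquad x\longmapsto(\log|f_i/f_0|(x))_{1\le i\le n+1}, \]
has empty interior. This image is $\sigma$-compact, so it is then meager.
\end{defn}

\begin{lem}\label{lem:tdim}
\begin{enumerate}[(1)]
\item If the value groups of all the fields $\mH(x)$ have rational rank at most $n$, the tropical dimension is at most $n$.
\item The same holds if $A$ is strictly affinoid over a non-Archimedean base field and $\dim\Proj G\le n$.
\item Let $A$ be the algebra of complex power series which converge absolutely on a closed polydisc in $\Cb^l$. If $Y$ lies in an analytic subset of dimension at most $n$ of an open subset of $\Cb^l\times\Pb^s$, the tropical dimension is at most $2n$.
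\end{enumerate}
\end{lem}

\begin{pf}
In (1) the image lies in the countable union of the rational hyperplanes. In (2), $Y$ is a compact analytic space of dimension at most $n$, and $\{f_0\cdots f_{n+1}\ne0\}$ is a countable union of compact analytic domains. The image of each is a finite union of polytopes of dimension at most $n$, by \cite[Th\'eor\`eme 3.2]{Duc}. In (3) let $G'$ be the image of $\Cb[z][T]$. A smooth map to $\Rb^{2n+1}$ sends a countable union of manifolds of real dimension at most $2n$ to a set of measure zero.
\end{pf}

\subsection{Regular zeros}

\begin{defn}
A \emph{regular zero} of a form $F$ in $N$ variables over a ring $B$ is a vector $z\in B^N$ such that $F(z)=0$ and $dF_z:B^N\to B$ is surjective.

A form over a graded ring $G$ has \emph{weight $a$} if its coefficients lie in $G_{da}$. A \emph{homogeneous regular zero} is a vector $z\in G_m^N$, for some $m\ge0$, such that $F(z)=0$ and $dF_z:G_m^N\to G_{d(a+m)}$ is surjective.

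A form of weight $a$ over a projective algebra is \emph{locally soluble} if for every $x\in Y$ the form $T_i^{-da}F$, where $T_i(x)\ne0$, has a regular zero over $\mH(x)$.
\end{defn}

Over a field in which $d$ is invertible, every non-trivial zero of a diagonal form with non-zero coefficients is regular.

\section{Some results on coverings and norms}\label{sec:3}

In this section and the next, $G$ is a projective algebra over a Tate Banach ring $A$, and $Y=Y(G)$.

\subsection{Colored coverings}

\begin{defn}
A \emph{standard covering} is a finite family $(g_\sigma)_{\sigma\in\Sigma}$ in some $G_e$, $e\ge1$, without common zeros on $Y$. Its \emph{pieces} are the compact sets
\[ Y_\sigma=\{x\in Y: |g_\sigma(x)|\ge|g_{\sigma'}(x)|\text{ for all }\sigma'\}. \]
Its \emph{nerve} $\Delta$ is the set of subsets $\tau\subset\Sigma$ with $\bigcap_{\sigma\in\tau}Y_\sigma\ne\varnothing$. A \emph{coloring with $n+1$ colors} is a map $\Sigma\to\{1,\dots,n+1\}$ which is injective on every $\tau\in\Delta$.
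\end{defn}

\begin{prop}\label{prop:color}
Suppose that $G$ has tropical dimension at most $n$. Then every open covering of $Y$ is refined by the pieces of a standard covering which has a coloring with $n+1$ colors.
\end{prop}

\begin{pf}
\emph{Step 1: a standard refinement.} This is the classical argument of rigid geometry. Each point has a basis of neighborhoods of the form
\[ W=\{|h_1|\le|h_0|,\dots,|h_r|\le|h_0|\}, \]
where the $h_i$ have the same positive degree and no common zeros. To see this, write the inequalities defining a basic neighborhood with radii in $\|\varpi\|^{\Qb}$, raise them to a power, put them over a common denominator $h_0$, and add the elements $\varpi^jT_i^{\deg h_0}$, for a large $j$, to the list.

Cover $Y$ by finitely many such sets $W^{(l)}$, each contained in a member of the given covering. Let $f_1,\dots,f_J$ be the products $\prod_lh^{(l)}_{i_l}$ in which at least one $i_l$ is zero. At every point, $\max_j|f_j|$ is the maximum over all products. So the $f_j$ have no common zeros, and the piece of $f_j$ lies in some $W^{(l)}$, hence in a member $U_j$ of the covering. By compactness these properties survive a small perturbation, and we may assume that $f_j\in G'$.

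\emph{Step 2: generic weights.} For $\theta\in\Rb^J$ put $p_j(x)=\log|f_j(x)|+\theta_j$ and $p=\max_jp_j$. By hypothesis, for $\theta$ outside a meager set there is no point where $n+2$ of the $p_j$ equal $p$. Choose such a $\theta$ close to $0$. By compactness there is $\eta>0$ such that at every point $x$:
\begin{enumerate}[(i)]
\item at most $n+1$ indices satisfy $p_j(x)\ge p(x)-\eta$;
\item for each of these indices, $x\in U_j$.
\end{enumerate}
After halving $\eta$ we may move $\theta$ slightly, so that $\theta_j\in\Qb\log\|\varpi\|$.

\emph{Step 3: barycentric subdivision.} Choose $\gamma\in\Qb\log\|\varpi\|$ with $0<(n+1)(n+2)\gamma<\eta$. For $\sigma\subset\{1,\dots,J\}$ with $1\le|\sigma|\le n+2$ put
\[ v_\sigma=\frac1{|\sigma|}\sum_{j\in\sigma}p_j+\gamma|\sigma|. \]
Fix $x$, and suppose that $v_\sigma(x)$ equals the maximum $V$ of these numbers. Comparison with singletons shows that the mean of the $p_j(x)$, $j\in\sigma$, is at least $p(x)-(n+1)\gamma$. Hence $p_j(x)\ge p(x)-\eta$ for all $j\in\sigma$. Therefore $c=|\sigma|$ is at most $n+1$, and $x\in U_j$ for all $j\in\sigma$.

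We claim that no other set of cardinality $c$ attains $V$. Let $S_i$ be the sum of the $i$ largest numbers among the $p_j(x)$. If two sets of cardinality $c$ attain $V$, the $c$-th and the $(c+1)$-th largest numbers coincide, so that $S_{c-1}+S_{c+1}=2S_c$. Moreover
\[ S_c+\gamma c^2=cV,\qquad S_{c\pm1}+\gamma(c\pm1)^2\le(c\pm1)V. \]
Adding the two inequalities gives $2\gamma\le0$, a contradiction.

For a sufficiently divisible integer $q>0$ there are integers $k_\sigma$ such that $g_\sigma=\varpi^{k_\sigma}\prod_{j\in\sigma}f_j^{q/|\sigma|}$ satisfies $\log|g_\sigma|=qv_\sigma$. The $g_\sigma$ with $|\sigma|\le n+1$, colored by $|\sigma|$, form the required covering.
\end{pf}

\subsection{The norm attached to a covering}

Fix a standard covering $(g_\sigma)$. The $g_\sigma$ have no common zeros on $\Proj G$ either. Indeed, a non-empty closed subset of $\Proj G$ contains a point whose residue field is finite over $A/\fm$ for a maximal ideal $\fm$, and such a point underlies a point of $Y$. Hence $G/(g_\sigma)_\sigma$ vanishes in large degrees, and $G$ is a finite module over the subring $A[g_\sigma:\sigma\in\Sigma]$. Choose homogeneous generators $\omega_1=1,\omega_2,\dots,\omega_r$ of this module. For $h\in G_m$ put
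\[ \|h\|=\inf\Big\{\sum\|a_{\beta,l}\| :\ h=\sum a_{\beta,l}\,g^\beta\omega_l,\ a_{\beta,l}\in A\Big\}, \]
where $\beta\in\Nb^\Sigma$ and only terms of degree $m$ occur.

Two finite generating sets of a module define equivalent quotient seminorms. As $I_m$ is closed, $\|\cdot\|$ is therefore a complete norm on $G_m$. By expanding the finitely many products $\omega_l\omega_{l'}$ we find a constant $C$, \emph{independent of the degrees}, such that
\begin{equation}\label{eqn:norm}
\|g^\beta\omega_l\|\le1,\quad\|ah\|\le\|a\|\|h\|,\quad\|g_\sigma h\|\le\|h\|,\quad\|hh'\|\le C\|h\|\|h'\|
\end{equation}
for $a\in A$ and homogeneous $h,h'$. The norm of a vector is the sum of the norms of its coordinates.

For a non-empty $\tau\subset\Sigma$ put $g_\tau=\prod_{\sigma\in\tau}g_\sigma$. For homogeneous $h\in G[1/g_\tau]$ put
\[ \|h\|_\tau=\lim_{M\to\infty}\|g_\tau^Mh\|, \]
which is a decreasing limit. Let $B_\tau$ be the separated completion of the ring $G[1/g_\tau]_0$. By \eqref{eqn:norm} its norm is equivalent to the operator norm of multiplication, so $B_\tau$ is a Banach ring. For $\tau=\{\sigma\}$ we write $\|\cdot\|_\sigma$ and $B_\sigma$.

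\begin{lem}\label{lem:nerve}
Every point of $\mM(B_\tau)$ defines a point of $\bigcap_{\sigma\in\tau}Y_\sigma$. If $\tau\notin\Delta$, then $\|g_\tau^M\|\to0$ as $M\to\infty$.
\end{lem}

\begin{pf}
A point of $\mM(B_\tau)$ restricts to a multiplicative seminorm on $G[1/g_\tau]_0$ which is bounded on $A$, that is, to a point of $Y$. For $\sigma\in\tau$ and $\sigma'\in\Sigma$, all the powers of $g_{\sigma'}/g_\sigma$ have seminorm at most $1$. Hence $|g_{\sigma'}/g_\sigma|\le1$ at this point. If $\tau\notin\Delta$, it follows that $\mM(B_\tau)$ is empty. So $B_\tau=0$, which means that $\|1\|_\tau=0$.
\end{pf}

\subsection{A spectral Hensel lemma}

\begin{lem}\label{lem:hensel}
There is $\ve_0>0$, depending only on $d$, with the following property. Let $B$ be a Banach ring and let $p(w)=w+\sum_{j=0}^dc_jw^j\in B[w]$, where each $c_j$ has spectral radius at most $\ve_0$. Then $p$ has a root $w_0\in B$ such that $p'(w_0)$ is invertible.
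\end{lem}

\begin{pf}
Regard the $c_j$ as indeterminates. Then $p$ has a unique root $w_0\in\Zb[[c_0,\dots,c_d]]$ without constant term, and $p'(w_0)^{-1}$ lies in the same ring. By the complex implicit function theorem, both series converge absolutely on a closed polydisc of some radius $2\ve_0$. In $B$ we have $\|c^\beta\|=O((2\ve_0)^{|\beta|})$, so both series can be evaluated there.
\end{pf}

\section{The local-global principle}\label{sec:4}

We first turn pointwise solutions into approximate solutions on the pieces of one fixed covering. It is essential that their norms stay bounded when the precision increases.

\begin{prop}\label{prop:local}
Suppose that $G$ has tropical dimension at most $n$, and let $(F_i)$ be a finite family of locally soluble forms of weight $a$. There are a standard covering $(g_\sigma)$ in some degree $e$, with a coloring with $n+1$ colors, and a constant $C_0$, such that the following holds. For every $\ve>0$ there are an integer $M\geq1$ and vectors $y_{i,\sigma},\rho_{i,\sigma}$ with coordinates in $G_{Me-a}$, of norm at most $C_0$, such that
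\begin{equation}\label{eqn:local}
\|F_i(y_{i,\sigma})\|\le\ve,\qquad\|(dF_i)_{y_{i,\sigma}}(\rho_{i,\sigma})-g_\sigma^{dM}\|\le\ve.
\end{equation}
\end{prop}

\begin{pf}
Let $x\in Y$, and let $F$ be one of the forms, dehomogenized at $x$. There are vectors $y,\rho$ over $\mH(x)$ with
\[ F(y+w\rho)=w+c_2w^2+\dots+c_dw^d. \]
Replacing $(y,\rho)$ by $(\lambda y,\lambda^{1-d}\rho)$ multiplies $c_j$ by $\lambda^{d(1-j)}$. Taking for $\lambda$ a high power of $\varpi^{-1}$, we get $|c_j|<\ve_0/2$. Now approximate $y$ and $\rho$ by fractions of homogeneous elements. We obtain a homogeneous $h$, vectors $y,\rho$ with coordinates in $G[1/h]_{-a}$, and an open neighborhood $U_x\subset\{h\ne0\}$ of $x$ on which all the coefficients of $F(y+w\rho)-w$ have absolute value less than $\ve_0/2$. We can use the same $h$ and $U_x$ for all the forms. Let $(g_\sigma)$ be the refinement of $(U_x)$ given by Proposition \ref{prop:color}.

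Fix $\sigma$ and $F$, and take $x$ with $Y_\sigma\subset U_x$. For a large $j$ put $t=h^{ej}/g_\sigma^{j\deg h}$. There are vectors $y_1,\rho_1$ over $G[1/g_\sigma]_{-a}$ which agree with $ty,t\rho$ on $Y_\sigma$. By Lemma \ref{lem:nerve}, $t$ is invertible in $B_\sigma$. Choose $v\in G[1/g_\sigma]_0$ close to $t^{-1}$. At the points of $\mM(B_\sigma)$, the polynomial
\[ p(w)=F(vy_1+wv\rho_1)\in B_\sigma[w] \]
equals $(tv)^dF(y+w\rho)$. So it satisfies the hypothesis of Lemma \ref{lem:hensel} if $v$ is close enough to $t^{-1}$. Let $w_0$ be the resulting root. No choice made so far depends on $\ve$.

Approximate $w_0$ and $p'(w_0)^{-1}$ by elements $w_1$ and $v_1$ of $G[1/g_\sigma]_0$, and put $y_2=vy_1+w_1v\rho_1$ and $\rho_2=v_1v\rho_1$. Then $F(y_2)=p(w_1)$ and $dF_{y_2}(\rho_2)-1=v_1p'(w_1)-1$ become arbitrarily small for $\|\cdot\|_\sigma$, while $\|y_2\|_\sigma$ and $\|\rho_2\|_\sigma$ stay bounded. By the definition of $\|\cdot\|_\sigma$, the vectors $g_\sigma^My_2$ and $g_\sigma^M\rho_2$ have the required properties for all large $M$.
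\end{pf}

\begin{thm}\label{thm:local_global}
Let $G$ be a projective algebra of tropical dimension at most $n$ over a Tate Banach ring. If $F_1,\dots,F_{b(n)}$ are locally soluble forms of the same weight, then $F=F_1\perp\dots\perp F_{b(n)}$ has a homogeneous regular zero.
\end{thm}

\begin{pf}
If $Y$ is empty, then $G_m=0$ for large $m$ and there is nothing to prove. Otherwise let $a$ be the weight, and fix the covering of Proposition \ref{prop:local}, with its coloring and its norm. We shall choose a small $\ve$, then the data \eqref{eqn:local}, and finally a large integer $K$ with $\sqrt K\ge2M$. The letter $C$ denotes constants independent of $\ve$, $M$ and $K$. The symbol $o(1)$ refers to $K\to\infty$.

Call a monomial $g^\beta$ \emph{negligible} if $\{\sigma:\beta_\sigma\ge\sqrt K/2\}\notin\Delta$. By Lemma \ref{lem:nerve} and \eqref{eqn:norm}, negligible monomials have norm $o(1)$, uniformly in $\beta$.

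\emph{Step 1: distributing the variables.} Put $D=(d-1)(n+1)$ and
\[ \Lambda=\{\alpha\in\Nb^\Sigma:|\alpha|=D,\ \supp\alpha\in\Delta\}. \]
The \emph{type} of $\alpha$ is the vector in $\Nb^{n+1}$ whose $c$-th entry is the sum of the $\alpha_\sigma$ with $\sigma$ of color $c$. There are $\binom{D+n}{n}=b(n)$ possible types, and we use them to index the forms $F_i$. Let $\Lambda_i$ be the set of elements of type $i$. Since the coloring is injective on members of $\Delta$,
\begin{equation}\label{eqn:types}
\alpha,\alpha'\in\Lambda_i,\ \alpha\ne\alpha'\quad\Longrightarrow\quad\supp\alpha\cup\supp\alpha'\notin\Delta.
\end{equation}
For each $\alpha\in\Lambda_i$ choose $\sigma(\alpha)\in\supp\alpha$, and put
\[ z_\alpha=g^{K\alpha-M1_{\sigma(\alpha)}}\,y_{i,\sigma(\alpha)},\qquad z_i=\sum_{\alpha\in\Lambda_i}z_\alpha,\qquad z=(z_i)_i, \]
where $1_\sigma\in\Nb^\Sigma$ is the basis vector. The coordinates of $z$ have degree $m=DKe-a$, and $\|z\|\le C$.

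\emph{Step 2: $z$ is an approximate zero.} Expand $F_i(z_i)$. Each $F_i(z_\alpha)$ has norm at most $\ve$. Every other term involves two distinct elements of $\Lambda_i$. By \eqref{eqn:types}, it is a negligible monomial times an element of norm at most $C$. The number of terms is fixed, so
\begin{equation}\label{eqn:error}
\|F(z)\|\le C\ve+o(1).
\end{equation}

\emph{Step 3: $dF_z$ is uniformly surjective.} Let $\mu=g^\beta\omega_l$ have degree $d(a+m)=dDKe$, so that $|\beta|\ge dDK-C$. We claim that there is a vector $\xi$ of degree $m$ with
\begin{equation}\label{eqn:generator}
\|\xi\|\le C,\qquad\|\mu-dF_z(\xi)\|\le C\ve+o(1),
\end{equation}
uniformly in $\mu$. Put $\tau=\{\sigma:\beta_\sigma\ge\sqrt K\}$. If $\tau\notin\Delta$, then $g^\beta$ is negligible and we take $\xi=0$. Otherwise $|\tau|\le n+1$, and
\[ \sum_{\sigma\in\tau}\Big\lfloor\frac{\beta_\sigma-\sqrt K}{(d-1)K}\Big\rfloor\ge\frac{|\beta|-|\Sigma|\sqrt K}{(d-1)K}-(n+1)\ge D-o(1), \]
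because $dD/(d-1)=D+n+1$. The left side is an integer, so it is at least $D$ for large $K$. Hence there is $\alpha\in\Lambda$ with
\[ \supp\alpha\subset\tau,\qquad\beta_\sigma-(d-1)K\alpha_\sigma\ge\sqrt K\quad\text{for all }\sigma\in\tau. \]
Let $i$ be its type, let $\sigma=\sigma(\alpha)$, and put $\gamma=\beta-(d-1)K\alpha-M1_\sigma$. Then $\gamma\in\Nb^\Sigma$, and its coordinates on $\tau$ are at least $\sqrt K/2$. Let $\xi$ be $g^\gamma\omega_l\rho_{i,\sigma}$ in the variables of $F_i$, and zero in the others. Then $\|\xi\|\le C$, and
\[ (dF_i)_{z_\alpha}(\xi)=g^{\beta-dM1_\sigma}\,\omega_l\,(dF_i)_{y_{i,\sigma}}(\rho_{i,\sigma}) \]
differs from $\mu$ by at most $C\ve$. Every other term of $dF_z(\xi)$ contains both $g^\gamma$ and a coordinate of some $z_{\alpha'}$ with $\alpha'\in\Lambda_i\setminus\{\alpha\}$. By \eqref{eqn:types}, $\tau\cup\supp\alpha'\notin\Delta$. So such a term is a negligible monomial times an element of norm at most $C$. This proves \eqref{eqn:generator}.

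Take $\ve$ small and then $K$ large, so that the error in \eqref{eqn:generator} is at most $1/8$. By $A$-linearity and the definition of the norm, for every $h\in G_{d(a+m)}$ there is then a vector $\xi$ of degree $m$ with
\begin{equation}\label{eqn:inverse}
\|\xi\|\le C\|h\|,\qquad\|h-dF_z(\xi)\|\le\|h\|/4.
\end{equation}

\emph{Step 4: Newton's method.} By \eqref{eqn:norm} we can fix one constant $C\ge1$ for which \eqref{eqn:inverse} holds and, for vectors of degree $m$ with $\|v\|\le1$,
\begin{gather*}
\|dF_{z+v}(\xi)-dF_z(\xi)\|\le C\|v\|\|\xi\|,\\
\|F(z+v+\xi)-F(z+v)-dF_{z+v}(\xi)\|\le C\|\xi\|^2\quad\text{if }\|\xi\|\le1.
\end{gather*}
Suppose that $\|v\|\le1/(4C^2)$. Then \eqref{eqn:inverse} holds at $z+v$ with $1/2$ in place of $1/4$. Summing a geometric series shows that $dF_{z+v}$ is surjective. If moreover $h=-F(z+v)$ has norm at most $1/(4C^3)$, the corresponding $\xi$ satisfies
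\[ \|F(z+v+\xi)\|\le\tfrac12\|h\|+C^3\|h\|^2\le\tfrac34\|h\|. \]
By \eqref{eqn:error} we may assume that $\|F(z)\|\le1/(16C^3)$. Iterate this correction, starting from $v=0$. The norms of the corrections add up to at most $4C\|F(z)\|\le1/(4C^2)$. So the iteration continues indefinitely, and it converges to a homogeneous regular zero of $F$.
\end{pf}

\section{Forms over analytic function fields}\label{sec:5}

In this section $R$ is one of the following Noetherian rings of finite dimension, and $d$ is invertible in the field $k$:
\begin{enumerate}[(A)]
\item a strictly affinoid algebra over a non-Archimedean base field $k$;
\item a dagger affinoid algebra over $k=\Cb$, which is Noetherian by \cite{Fri};
\item a complete Noetherian local ring with residue field $k$.
\end{enumerate}
Each class is stable under taking quotients by prime ideals.

\subsection{Valuations}

\begin{defn}
An \emph{$R$-field} is a finitely generated extension $L$ of $\kappa(\fp)$, for a prime $\fp\subset R$. Its \emph{dimension} is $\dim L=\dim R/\fp+\trdeg(L/\kappa(\fp))$.
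\end{defn}

Let $C\subset L$ be a finitely generated $R$-algebra with fraction field $L$. The dimension inequality \cite[Theorem 15.5]{Mat} gives, for every prime $\mathfrak q\subset C$,
\begin{equation}\label{eqn:dim}
\operatorname{ht}\mathfrak q+\dim\kappa(\mathfrak q)\le\dim L.
\end{equation}

Until Theorem \ref{thm:main} we fix $n\ge0$ and an integer $\nu$ such that
\begin{itemize}
\item $u_d(E)\le\nu$ for all $R$-fields $E$ of dimension less than $n$;
\item $u_d(E)\le\nu$ for all finitely generated $E/k$ with $\trdeg(E/k)\le n$.
\end{itemize}
We put $N_0=d^n(\nu+1)$.

\begin{lem}\label{lem:valuation}
Let $L$ be an $R$-field of dimension at most $n$. Let $H$ be its completion for a non-trivial non-Archimedean absolute value which is at most $1$ on $R$. Then $|H^\times|$ has rational rank at most $n$, and $u_d(H)<N_0$.
\end{lem}

\begin{pf}
The valuation ring of $L$ is the filtered union of its finitely generated $R$-subalgebras $C$ with fraction field $L$. Let $\mathfrak q\ne0$ be the center of the valuation on $C$. By Abhyankar's inequality \cite[Theorem 1]{Abh}, the rational rank is at most $\operatorname{ht}\mathfrak q\le n$. The residue field $\widetilde H$ is the filtered union of the fields $\kappa(\mathfrak q)$, which have dimension less than $n$ by \eqref{eqn:dim}. Hence $u_d(\widetilde H)\le\nu$.

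The group $|H^\times|$ has at most $d^n$ classes modulo $d$-th powers. So a diagonal form in $N_0$ variables with non-zero coefficients has $\nu+1$ coefficients whose absolute values lie in the same class. After rescaling the form and the variables, these coefficients are units. The reduction of the corresponding subform has a regular zero, which lifts by Hensel's lemma.
\end{pf}

\begin{lem}\label{lem:affinoid}
In case (A), let $L$ be an $R$-field of dimension at most $n$. Let $H$ be its completion for an absolute value which restricts to a point of $\mM(R)$. Then $u_d(H)\le\nu$.
\end{lem}

\begin{pf}
By Noether normalization, $L$ is finite over a field
\[ \Frac(k\langle z_1,\dots,z_l\rangle)(t_1,\dots,t_m),\qquad l+m\le n. \]
So $H$ is finite over the closure $H_0$ of $k(z,t)$. Let $H_1$ be the separable closure of $H_0$ in $H$. By Krasner's lemma, $H_1$ has a dense subfield $E$ which is finite over $k(z,t)$. Elements close to $1$ are $d$-th powers, so $H_1^\times=E^\times H_1^{\times d}$. Moreover $H^q\subset H_1$ for some power $q\equiv1\pmod d$ of the characteristic exponent. Hence $H^\times=E^\times H^{\times d}$, and every diagonal form over $H$ is equivalent to one over $E$.
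\end{pf}

\subsection{The degeneracy divisor}

A diagonal form has no regular zero at a point where all its coefficients vanish. The next lemma removes this obstacle by a linear substitution, followed by a division.

\begin{lem}\label{lem:divisor}
Let $C$ be a finitely generated $R$-algebra which is a domain, with fraction field of dimension at most $n$. Let $\delta\in C$ be a non-zero non-unit. Let $P$ be a diagonal form in $b(n)N_0$ variables whose coefficients divide $\delta$ in $C$. Then for every large integer $r$ there are vectors $y,\rho$ over $C$ and a binary form $Q$ over $C$ such that
\[ P(\lambda y+\mu\rho)=\delta^{2r}Q(\lambda,\mu),\qquad Q\equiv\lambda^{d-1}\mu\pmod{(\delta,\mu^2)}. \]
\end{lem}

\begin{pf}
Let $B=\widehat C[1/\delta]$, with its $\delta$-adic norm. As $C[1/\delta]$ is dense in $B$, each field $\mH(x)$, $x\in\mM(B)$, is the completion of a residue field of $C$ for an absolute value as in Lemma \ref{lem:valuation}. By Lemma \ref{lem:tdim}(1), $B[T_0]$ has tropical dimension at most $n$. The form $P$ is a sum of $b(n)$ diagonal forms in $N_0$ variables whose coefficients are units of $B$, and these are locally soluble by Lemma \ref{lem:valuation}. By Theorem \ref{thm:local_global}, $P$ has a regular zero over $B$.

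Clearing denominators, we get for all large $r$ vectors $\hat y,\hat\rho$ over $\widehat C$ with $P(\hat y)=0$ and $dP_{\hat y}(\hat\rho)=\delta^r$. Approximate them modulo $\delta^{2r+1}$ by vectors $y,\rho'$ over $C$, and put $\rho=\delta^r\rho'$. In $P(\lambda y+\mu\rho)$, the coefficient of $\lambda^d$ lies in $\delta^{2r+1}C$, that of $\lambda^{d-1}\mu$ lies in $\delta^{2r}(1+\delta C)$, and the others lie in $\delta^{2r}C$.
\end{pf}

\subsection{The main theorem}

We first put the local-global principle in the form in which it is used for the second time.

\begin{lem}\label{lem:global}
Suppose that $R$ is a domain, and not a field in case (C). Let $G=R[T_0,\dots,T_s]/I$ be a graded domain with $G_0=R$ and $G_1\neq0$, such that the function field of $\Proj G$ has dimension at most $n$. Let $F_1,\dots,F_{b(2n)}$ be forms of the same weight over $G$. Assume that for every $i$ and every $\fp\in\Proj G$ one of the following holds:
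\begin{enumerate}[(1)]
\item $F_i$ has a regular zero over $\kappa(\fp)$;
\item $F_i=F'\perp F''$, where $F''$ is diagonal in $N_0$ variables and has no coefficient in $\fp$.
\end{enumerate}
Then $F_1\perp\dots\perp F_{b(2n)}$ has a homogeneous regular zero.
\end{lem}

\begin{pf}
By \eqref{eqn:dim}, $\Proj G$ and all its residue fields have dimension at most $n$.

In case (A), submodules of finite free $R$-modules are closed, so $G$ is a projective algebra. The forms are locally soluble by Lemma \ref{lem:affinoid}. We conclude by Lemma \ref{lem:tdim}(2) and Theorem \ref{thm:local_global}.

In case (C), choose $\varpi\ne0$ in the maximal ideal. The ring $R$ is $\varpi$-adically complete, and $G[1/\varpi]$ is a projective algebra over $R[1/\varpi]$. Lemma \ref{lem:valuation} applies to all the fields $\mH(x)$, so the forms are locally soluble and the tropical dimension is at most $n$. Theorem \ref{thm:local_global} gives a homogeneous regular zero over $G[1/\varpi]$. In this case the conclusion of the lemma is to be understood over $G[1/\varpi]$, which is a graded domain with the same function field as $G$.

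In case (B), write $R$ as a quotient of the ring $W$ of germs on a closed polydisc $\mathbb D_0\subset\Cb^l$. Choose finitely many homogeneous generators of the kernel of $W[T]\to G$, and lifts of the coefficients of the $F_i$. They are holomorphic near $\mathbb D_0$, and the generators define an analytic space $Z$ near $\mathbb D_0\times\Pb^s$. The points of $Z$ over $\mathbb D_0$ are the closed points of $\Proj G$, and they have the same completed local rings. At these points $Z$ has dimension at most $n$, and each $F_i$ has a regular zero over $\Cb$, since $N_0\ge2$. Both conditions are open. So they hold over a closed polydisc $\mathbb D$ which is slightly larger than $\mathbb D_0$.

Let $A\subset W$ be the Banach algebra of series which converge absolutely on $\mathbb D$. Let $G_A$ be the quotient of $A[T]$ by the degreewise closure of the ideal of our generators. Then $Y(G_A)$ is the part of $Z$ over $\mathbb D$. Lemma \ref{lem:tdim}(3) and Theorem \ref{thm:local_global} give a homogeneous regular zero over $G_A$. For every maximal ideal $\fm\subset W$ and every $j$, the map $A[T]_m\to G_m/\fm^jG_m$ is continuous, because it factors through a space of jets. By Krull's intersection theorem, $A[T]\to G$ therefore factors through $G_A$. The image of our zero in $G$ is again regular, since $G_m$ is generated over $R$ by the monomials in $T$.
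\end{pf}

\begin{thm}\label{thm:main}
Let $R$ and $k$ be as in (A), (B) or (C), with $d$ invertible in $k$. Let $n$ and $u$ be integers such that $u_d(E)\le u$ for every finitely generated extension $E/k$ of transcendence degree at most $n$. Then every $R$-field $L$ of dimension at most $n$ satisfies
\[ u_d(L)<(4d)^{2n(n+1)}(u+1). \]
\end{thm}

\begin{pf}
We argue by induction on $n\ge0$. The integer $\nu$ defined by $\nu+1=(4d)^{2(n-1)n}(u+1)$ then satisfies our standing assumptions. Put
\[ N=b(2n)\,(n\,b(n)+1)\,N_0. \]
Since $(n\,b(n)+1)d^n\le(n+1)(4d)^nd^n\le(4d)^{2n}$, we have $N\le(4d)^{4n}(\nu+1)$. So it is enough to show that every diagonal form $P$ in $N$ variables over $L$, with non-zero coefficients, has a non-trivial zero.

Replace $R$ by its image in $L$. If we are in case (C) and $R=k$, the hypothesis applies directly. Otherwise choose generators $\varphi_1,\dots,\varphi_s$ of $L$ over $\Frac R$, and let
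\[ G=R[T_0,\varphi_1T_0,\dots,\varphi_sT_0]\subset L[T_0]. \]
After clearing denominators, $P$ is a form of some weight $a\ge1$ over $G$. Let $\delta$ be the product of its coefficients. The degree $q$ of $\delta$ is a positive multiple of $d$.

\emph{Step 1: charts along $\delta=0$.} Given finitely many pairwise incomparable points of $\Proj G$, there is in every large degree an element of $G$ which vanishes at none of them. Indeed, take for each point a homogeneous element which vanishes at all the others but not at it, adjust its degree with a power of a suitable generator of degree one, and add these elements.

Apply this to the generic points of $V(\delta)$, in two consecutive degrees. We get $t_1=t_1't_1''$, with $\deg t_1'=\deg t_1''+1$, such that $V(\delta,t_1)$ has smaller dimension than $V(\delta)$. Repeat with $V(\delta,t_1)$, and so on. As $\dim V(\delta)\le n-1$, we cover $V(\delta)$ by charts $\{t_l\ne0\}$, $1\le l\le n'$, with $n'\le n$, each of which meets $V(\delta)$. If $V(\delta)$ is empty, then $n'=0$. The element $\ell_l=t_l'/t_l''$ is a unit of degree one in $G[1/t_l]$.

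\emph{Step 2: change of variables.} Setting some variables equal to zero, we may assume that $P$ is the sum, over $1\le i\le b(2n)$, of forms
\[ P_{i,0}\perp P_{i,1}\perp\dots\perp P_{i,n'}, \]
where $P_{i,0}$ has $N_0$ variables and the others have $b(n)N_0$ variables. For $l\ge1$ apply Lemma \ref{lem:divisor} to the ring $G[1/t_l]_0$, the element $\ell_l^{-q}\delta$ and the form $\ell_l^{-da}P_{i,l}$. We use the same $r$ for all $i$ and $l$. Let $\bar y_{i,l}$, $\bar\rho_{i,l}$ and $\bar Q_{i,l}$ be the resulting data.

Let $j$ be a large integer. The degrees of $t_l'$ and $t_l''$ are coprime, so there is a monomial $s_l$ in these two elements, of degree $jq$, in which both exponents are large. Then
\[ y_{i,l}=s_l\bar y_{i,l},\qquad\rho_{i,l}=s_l\bar\rho_{i,l},\qquad Q_{i,l}=s_l^d\,\ell_l^{\,da-2rq}\,\bar Q_{i,l} \]
are defined over $G$, and $P_{i,l}(\lambda y_{i,l}+\mu\rho_{i,l})=\delta^{2r}Q_{i,l}(\lambda,\mu)$. Put
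\[ F_i=\delta^{dj-2r}P_{i,0}\perp Q_{i,1}\perp\dots\perp Q_{i,n'},\qquad F=F_1\perp\dots\perp F_{b(2n)}. \]
All the coefficients of $F$ have degree $da+djq-2rq$, which is a multiple of $d$. Let $\Phi$ be the linear substitution over $G$ which multiplies the variables of $P_{i,0}$ by $\delta^j$, and sends the variables $(\lambda,\mu)$ of $Q_{i,l}$ to $\lambda y_{i,l}+\mu\rho_{i,l}$. Then
\begin{equation}\label{eqn:subst}
P\circ\Phi=\delta^{2r}F.
\end{equation}

\emph{Step 3: conclusion.} Let $\fp\in\Proj G$. If $\delta\notin\fp$, the first summand of $F_i$ satisfies condition (2) of Lemma \ref{lem:global}. If $\delta\in\fp$, then $\fp$ lies in a chart $\{t_l\ne0\}$, and $(1,0)$ is a regular zero of $Q_{i,l}$ over $\kappa(\fp)$, so condition (1) holds. Hence $F$ has a homogeneous regular zero $z$ over $G$, or over $G[1/\varpi]$ in case (C). In particular $dF_z\ne0$.

By \eqref{eqn:subst}, $P(\Phi z)=0$ and $dP_{\Phi z}\circ\Phi=\delta^{2r}dF_z\ne0$. As $d\ge2$, this forces $\Phi z\ne0$. Dividing by a power of $T_0$ gives a non-trivial zero of $P$ over $L$.
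\end{pf}

\subsection{Systems of forms and Brauer groups}

\begin{lem}\label{lem:symbols}
For every field $L$, each element of $K_2(L)/d$ is a sum of at most $u_d(L)$ symbols.
\end{lem}

\begin{pf}
Let $\theta_t=\sum_{i=1}^t\{a_i,b_i\}$. Define diagonal forms by $f_1=b_1X_1^d$ and $f_t=a_tf_{t-1}+b_tX_t^d$. Let $x\in L^t$ be non-zero and put $c=f_t(x)$. We show by induction on $t$ that $\theta_t$ is a sum of $t-1$ symbols if $c=0$, and a sum of $t-1$ symbols and a symbol $\{\ast,c\}$ if $c\ne0$. The lemma follows, because $f_t$ has a non-trivial zero when $t>u_d(L)$.

Write $x=(x',x_t)$. If $x'=0$, then $\{a_t,b_t\}=\{a_t,c\}$. Otherwise put $c'=f_{t-1}(x')$. If $c'=0$, then $\theta_t$ is a sum of $t-1$ symbols by induction, and both assertions hold. So assume that $c'\neq0$. By induction $\theta_t$ is a sum of $t-2$ symbols and of
\[ \{a',c'\}+\{a_t,b_t\}=\{a'b_t,c'\}+\{a_tc',b_t\}, \]
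for some $a'$. If $x_t=0$, the last symbol is $\{b_t^{-1},c\}$. If $x_t\ne0$, it equals $\{v,w\}$, where $v=a_tc'$, $w=b_tx_t^d$ and $v+w=c$. By the Steinberg relations, $\{v,w\}$ is zero if $c=0$, and equals $\{-v/w,c\}$ otherwise.
\end{pf}

The following statement gathers the consequences of this section.

\begin{cor}\label{cor:summary}
Let $k$ be an algebraically closed field, and let $L_0$ be one of the following fields:
\begin{enumerate}[(a)]
\item the fraction field of a complete Noetherian local domain of dimension $l$ with residue field $k$, for example $k((z_1,\dots,z_l))$;
\item for $k$ a valued base field, the fraction field of the ring of convergent power series in $l$ variables, or of an affinoid or dagger affinoid domain of dimension $l$ (strict if $k$ is non-Archimedean, dagger if $k=\Cb$);
\item for $k=\Cb$, the field of germs of meromorphic functions along a connected compact subset $K$ of a normal complex space of dimension $l$, where $K$ has a basis of Stein neighborhoods.
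\end{enumerate}
Let $L/L_0$ be an extension of transcendence degree $m$, put $n=l+m$, and let $d$ be invertible in $k$. Put $N(n,d)=(4d)^{2n(n+1)}(d^n+1)$.
\begin{enumerate}[(1)]
\item One has $u_d(L)<N(n,d)$. In particular the $u$-invariant of $L$ is finite if $2$ is invertible in $k$.
\item If $d!$ is invertible in $k$, any $r$ forms over $L$ of positive degrees at most $d$ have a common non-trivial zero, as soon as the number of variables exceeds a bound depending only on $n$, $d$ and $r$.
\item Every class in $\operatorname{Br}(L)$ killed by $d$ is a sum of fewer than $N(n,d)$ classes of cyclic algebras of degree $d$. Its index divides $d^{N(n,d)}$.
\end{enumerate}
\end{cor}

\begin{pf}
In each case $L_0$ is a filtered union of fraction fields of domains $R$ of type (A), (B) or (C) and of dimension at most $l$. For convergent series, use smaller and smaller polydiscs. A non-Archimedean dagger affinoid domain is finite over the ring of overconvergent series in $l$ variables, by Noether normalization \cite{GK}. We may replace it by that ring, which is a union of strictly affinoid algebras of polydiscs. In case (c), embed a relatively compact Stein neighborhood of $K$ as a closed subspace of an affine space, and intersect it with a closed polydisc containing $K$. The ring of germs along this intersection is dagger affinoid, and we take for $R$ its image in $\mO(K)$.

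The coefficients of a form over $L$ then lie in an $R$-field of dimension at most $n$, for one of these rings $R$. By the theorem of Tsen and Lang we can take $u=d^n$ in Theorem \ref{thm:main}. This proves (1).

Brauer's theorem \cite{Bra} (see \cite{Woo} for explicit bounds) states that any $r$ forms of positive degrees at most $d$ over a field $L$ have a common non-trivial zero when the number of variables is large in terms of $r$, $d$ and $u_2(L),\dots,u_d(L)$. This proves (2).

The field $L$ contains a primitive $d$-th root of unity. By the Merkurjev--Suslin theorem \cite{MS}, $K_2(L)/d$ is isomorphic to the $d$-torsion of $\operatorname{Br}(L)$, and symbols correspond to cyclic algebras. So (3) follows from Lemma \ref{lem:symbols}.
\end{pf}

The theorem also applies over arithmetic base fields.

\begin{cor}
Let $k$ be a non-Archimedean local field whose residue characteristic does not divide $d$. Let $L$ be an $R$-field of dimension at most $n$, where $R$ is strictly $k$-affinoid. For example, $L$ may be the function field of an $n$-dimensional variety over $k$. Then $u_d(L)$ and the symbol length in $K_2(L)/d$ are bounded in terms of $n$ and $d$ only.
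\end{cor}

\begin{pf}
A finitely generated extension $E/k$ of transcendence degree at most $n$ is an $\mO_k$-field of dimension at most $n+1$. Function fields of transcendence degree at most $n+1$ over a finite field have $u_d\le d^{n+2}$, by \cite{Lang}. So case (C) of Theorem \ref{thm:main} bounds $u_d(E)$. Case (A) then bounds $u_d(L)$, and Lemma \ref{lem:symbols} bounds the symbol length.
\end{pf}

\section{Conclusions}\label{sec:6}

Our bounds are uniform, but we do not expect them to be sharp. The form whose coefficients are the monomials $z_1^{i_1}\cdots z_n^{i_n}$ with $0\le i_j<d$ shows that $u_d(\Cb((z_1,\dots,z_n)))\ge d^n$, and the algebraic case suggests that equality holds. For fixed $n$, our bound for diagonal forms is polynomial in $d$. Brauer's theorem does not preserve this feature, so we have not shown that these fields are $C_i$ for some $i$.

A Stein space $X$ in the sense of \cite{BBK} is exhausted by dagger affinoid spaces, and our bounds are the same for all the members of an exhaustion. We have not proved the corresponding theorem for the field of meromorphic functions on the whole of $X$. A Mittag-Leffler argument would need a Runge approximation theorem for the zeros constructed here, together with control of the exponent $r$ of Lemma \ref{lem:divisor} at infinity. A similar difficulty restricts the generic comparison theorem of \cite{Ben2} to surfaces; see the discussion in \cite{Ben3}.

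\end{document}
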